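# The failure of rational dilation in every connectivity greater than two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rational dilation holds on the disc and the annulus. It is known to fail on triply connected domains, and on finitely connected domains with at least two holes whose Schottky double is hyperelliptic. We prove that it fails on every plane domain with at least two holes, finitely or infinitely many, and that a 4×4 matrix is always a counterexample. We also determine all plane domains on which a contractive $H^\infty$ calculus is completely contractive, and all finite bordered Riemann surfaces on which rational dilation holds.

## 1. Introduction

A compact set $X\subset\mathbb C$ is a *spectral set* for a Hilbert space operator $T$ if it contains the spectrum of $T$ and $\|r(T)\|\le\sup_X|r|$ for all rational $r$ with poles off $X$. *Rational dilation holds on $X$* if every such $T$ dilates to a normal operator with spectrum in $\partial X$. By Arveson's theorem [Ar], $T$ has such a dilation exactly when the same inequality holds for all matrix-valued rational functions.

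**Previous results.** Rational dilation holds on the disc (Sz.-Nagy), on simply connected sets (Berger, Foiaş, Lebow; see [Pa]) and on the annulus (Agler [A1]). There is no 2×2 counterexample (see [A2]). The best negative results that I know of are these.

* Agler, Harland and Raphael [AHR] found a 4×4 counterexample on one triply connected domain, by machine computation.
* Dritschel and McCullough [DM] proved failure on every triply connected domain with analytic boundary.
* Pickering [Pi] proved failure on domains of finite connectivity $n\ge3$ with analytic boundary and hyperelliptic double.

These results are sometimes summarised as failure "for two or more holes". However, Pickering's domains depend on $2n-3$ of the $3n-6$ conformal moduli. So the generic domain of each connectivity $n\ge4$ is not covered, and neither is any infinitely connected domain.

**New results.** Write $\hat{\mathbb C}$ for the Riemann sphere.

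**Theorem 1.** *Let $X\subset\mathbb C$ be compact. Suppose $X$ contains a domain $U$ such that $\hat{\mathbb C}\setminus X$ meets at least three components of $\hat{\mathbb C}\setminus U$. Then there are a 4×4 matrix $T$ having $X$ as a spectral set, and a 2×2 rational matrix function $F$ with poles off $X$, such that $\|F(T)\|>\sup_X\|F\|$.*

In particular, on the closure of a domain bounded by $n$ disjoint Jordan curves, rational dilation holds if and only if $n\le2$.

**Theorem 2.** *For an arbitrary domain $\Omega\subset\mathbb C$ the following are equivalent.*

*(a) If an operator $T$ has spectrum in $\Omega$ and $\|h(T)\|\le\|h\|_\infty$ for all $h\in H^\infty(\Omega)$, then the same inequality holds for matrix-valued $h$.*

*(b) Statement (a) holds for 4×4 matrices $T$ and 2×2 matrix functions.*

*(c) There is a domain $\Omega^*\supset\Omega$ in $\hat{\mathbb C}$, with at most two complementary components, to which every $h\in H^\infty(\Omega)$ extends with the same norm.*

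**Theorem 3.** *Let $R$ be a finite bordered Riemann surface other than a disc or an annulus. Let $A(R)$ be the algebra of functions continuous on $\overline R$ and holomorphic in $R$. Then $A(R)$ has a finite-dimensional unital contractive representation that is not 2-contractive.*

We do not decide whether 3×3 counterexamples exist. Nor do we treat compact sets that fail the hypothesis of Theorem 1, such as Swiss cheeses.

**The idea.** Bell [B1, Theorem 4.1] observed that a quotient of two kernel-type objects obeying the same boundary identity is a meromorphic *function* on the Schottky double, as are the Ahlfors maps $f_a$. We apply this to
$$p=\frac{\omega}{L(\cdot,a)L(\cdot,b)},$$
where $L$ is the Garabedian kernel and $\omega\,dz$ is holomorphic and real along the boundary. The reflection law of $p$ is $\bar p=-p/(f_af_b)$. It says that, for real $\eta$, the matrix
$$\begin{pmatrix}f_a&\eta p\\ \eta p&f_b\end{pmatrix}$$
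has orthogonal columns on the boundary, so its norm is $1+O(\eta^2)$. With two holes there are two independent choices of $\omega$. One of them gives a gain of first order in $\eta$ on a suitable 4×4 matrix.

Section 2 contains the linear algebra. Sections 3 and 4 give bounds for $p$ that do not depend on the connectivity. Section 5 deduces Theorems 1 and 2. Section 6 is independent and proves Theorem 3.

## 2. The 4×4 construction

**Proposition 4.** *Let $a\ne b$ be points of a domain $U$. Let $\mathcal F$ be a family of holomorphic maps $U\to\overline{\mathbb D}$ that is compact under locally uniform convergence and invariant under composition with automorphisms of $\mathbb D$. Let $f,g\in\mathcal F$ satisfy $f(a)=g(b)=0$, $f'(a)=\gamma_a>0$ and $g'(b)=\gamma_b>0$. Assume:*

*(i) If $h\in\mathcal F$ and $h(a)=0$, then $|h'(a)|\le\gamma_a$, with equality only for unimodular multiples of $f$. The same holds for $b,\gamma_b,g$.*

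*(ii) $f(b)\ne0$, $\ |f'(b)|<\gamma_b(1-|f(b)|^2)$ and $|g'(a)|<\gamma_a(1-|g(a)|^2)$.*

*(iii) $p_1,p_2$ are holomorphic on $U$ and vanish at $a$ and $b$, and the vectors $(p_j'(a),p_j'(b))$, $j=1,2$, are linearly independent over $\mathbb R$.*

*Then for every $M>0$ there are $p\in\{p_1,p_2\}$, $\eta>0$ and a 4×4 matrix $T$ with spectrum $\{a,b\}$ such that $\|h(T)\|\le1$ for all $h\in\mathcal F$, but*
$$\left\|\begin{pmatrix}f(T)&\eta p(T)\\ \eta p(T)&g(T)\end{pmatrix}\right\|^2>1+M^2\eta^2 .$$

*Proof.* Let $e_0,e_1$ be the standard basis of $\mathbb C^2$, and write $u=u_0e_0+u_1e_1$. Let $Je_0=e_1$ and $Je_1=0$. Recall that $\|\lambda+\mu J\|<1$ if and only if $|\mu|<1-|\lambda|^2$.

Put $T_a=a+J/\gamma_a$ and $T_b=b+J/\gamma_b$. Then $f(T_a)=g(T_b)=J$. By (ii), the matrices
$$A=f(T_b)=\beta+sJ,\qquad D=g(T_a)=\alpha+rJ$$
are strict contractions, and $\beta\neq0$. For $p\in\{p_1,p_2\}$ write $p(T_a)=p_aJ$ and $p(T_b)=p_bJ$.

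**Step 1: choice of a coupling.** For a 2×2 matrix $B$, define $x,y,\xi,\theta\in\mathbb C^2$ by
$$(I-A^*A)x=A^*Be_1-Be_0,\qquad \xi=Ax+Be_1,$$
$$(I-D^*D)y=D^*B^*e_1-B^*e_0,\qquad \theta=Dy+B^*e_1 .$$
The map $B\mapsto(y_0,\theta_1,\bar\xi_1,\bar x_0)\in\mathbb C^4$ is conjugate-linear. We claim that its rank is at least 3.

Suppose $B$ is in its kernel. Then
$$Be_1=\xi-Ax=\xi_0e_0-\beta x_1e_1,\qquad Be_0=A^*\xi-x=\bar\beta\xi_0e_0-x_1e_1 .$$
With $B_{ij}=\langle Be_j,e_i\rangle$, this gives $B_{00}=\bar\beta B_{01}$ and $B_{11}=\beta B_{10}$. The same computation for $B^*$ gives $B_{00}=\alpha B_{10}$. Since $\beta\ne0$, the entry $B_{10}$ determines $B$. This proves the claim.

By (iii), the two vectors $(p_a,\bar p_a,p_b,\bar p_b)$, for $p=p_1,p_2$, are linearly independent over $\mathbb C$. They cannot both annihilate a subspace of dimension 3. After scaling $B$, we can therefore fix $p$ and $B$ with
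$$p_ay_0+\bar p_a\theta_1+p_b\bar\xi_1+\bar p_b\bar x_0=1. \tag{1}$$

**Step 2: the operator.** For small $\varepsilon>0$, give $\mathbb C^2\oplus\mathbb C^2$ the inner product
$$\langle(u,v),(u',v')\rangle_\varepsilon=\langle u,u'\rangle+\langle v,v'\rangle+\varepsilon\langle Bu,v'\rangle+\varepsilon\langle v,Bu'\rangle .$$
Put $\kappa_a=\langle(I-A^*A)x,x\rangle$, $\kappa_b=\langle(I-D^*D)y,y\rangle$ and $\delta=1/(8M^2)$. Define
$$t_a=\sqrt{1-(\kappa_a+\delta)\varepsilon^2},\qquad t_b=\sqrt{1-(\kappa_b+\delta)\varepsilon^2},$$
$$T=T_\varepsilon=(a+t_aJ/\gamma_a)\oplus(b+t_bJ/\gamma_b).$$
If $h(a)=0$, then $h(T)$ has the form $\sigma J\oplus A'$. For $Z=(u,v)$ we then have
$$\|Z\|_\varepsilon^2-\|h(T)Z\|_\varepsilon^2=(1-|\sigma|^2)|u_0|^2+|u_1|^2+\langle(I-A'^*A')v,v\rangle+2\varepsilon\operatorname{Re}\langle(B-\sigma A'^*BJ)u,v\rangle. \tag{2}$$

**Step 3: for small $\varepsilon$, $\|h(T)\|_\varepsilon\le1$ for all $h\in\mathcal F$.** Otherwise there are $\varepsilon_k\to0$ and nonconstant $h_k\in\mathcal F$ with $\|h_k(T_{\varepsilon_k})\|_{\varepsilon_k}>1$. Automorphisms of $\mathbb D$ map contractions to contractions, so composing $h_k$ with one preserves this inequality.

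We may thus assume that $h_k(a)=0$ and $h_k\to h\in\mathcal F$. Then $\|h(T_a)\|\ge1$ or $\|h(T_b)\|\ge1$. In the second case, renormalise so that $h_k(b)=0$ and exchange the roles of $a$ and $b$. By (i), after a rotation, we may assume that $h_k(a)=0$ and $h_k\to f$.

Now $h_k(T_{\varepsilon_k})=\sigma_kJ\oplus A_k$, where $|\sigma_k|\le t_a$, $\sigma_k\to1$ and $A_k\to A$. Minimising over $v$ shows that (2) is at least
$$(\kappa_a+\delta)\varepsilon_k^2|u_0|^2+|u_1|^2-\varepsilon_k^2\|N_ku\|^2,\qquad N_k=(I-A_k^*A_k)^{-1/2}(B-\sigma_kA_k^*BJ).$$
The matrices $N_k$ converge, and $\|N_ke_0\|^2\to\kappa_a$ by the definition of $x$. So there is a constant $C$ with $\|N_ku\|^2\le(\kappa_a+\delta)|u_0|^2+C|u_1|^2$ for large $k$. Hence (2) is nonnegative for large $k$, a contradiction.

**Step 4: the matrix inequality.** Let $X=(e_0,\varepsilon x)$ and $Y=(\varepsilon y,e_0)$. By (2),
$$\|X\|_\varepsilon^2-\|f(T)X\|_\varepsilon^2=\big((\kappa_a+\delta)+\kappa_a-2\kappa_a\big)\varepsilon^2+O(\varepsilon^4)=\delta\varepsilon^2+O(\varepsilon^4).$$
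The same holds for $Y$ and $g$. Up to errors $O(\varepsilon^2)$,
$$f(T)X=(e_1,\varepsilon Ax),\qquad p(T)Y=(\varepsilon p_ay_0e_1,\ p_be_1),$$
$$g(T)Y=(\varepsilon Dy,e_1),\qquad p(T)X=(p_ae_1,\ \varepsilon p_bx_0e_1).$$
Therefore, by (1),
$$\langle p(T)Y,f(T)X\rangle_\varepsilon+\langle g(T)Y,p(T)X\rangle_\varepsilon=\varepsilon(p_ay_0+p_b\bar\xi_1)+\varepsilon(\bar p_a\theta_1+\bar p_b\bar x_0)+O(\varepsilon^2)=\varepsilon+O(\varepsilon^2).$$
Take $\eta=\varepsilon/(2M^2)$. Since $\|X\|_\varepsilon^2+\|Y\|_\varepsilon^2=2+O(\varepsilon^2)$,
$$\|f(T)X+\eta p(T)Y\|_\varepsilon^2+\|\eta p(T)X+g(T)Y\|_\varepsilon^2-(1+M^2\eta^2)\big(\|X\|_\varepsilon^2+\|Y\|_\varepsilon^2\big)$$
$$\ge-2\delta\varepsilon^2+2\eta\varepsilon-2M^2\eta^2+O(\varepsilon^3)=\frac{\varepsilon^2}{4M^2}+O(\varepsilon^3).$$
This is positive for small $\varepsilon$. Finally, write $T$ in an orthonormal basis for $\langle\cdot,\cdot\rangle_\varepsilon$. ∎

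## 3. A Harnack inequality for the Garabedian kernel

Call a bounded domain *regular* if its boundary consists of finitely many disjoint analytic Jordan curves. Let $\Omega$ be regular, with positive unit tangent $\tau$, Hardy space $H^2\subset L^2(\partial\Omega,ds)$, Szegő kernel $S$ and Garabedian kernel $L$. Write $S_w=S(\cdot,w)$ and $L_w=L(\cdot,w)$. We use the following classical facts; see [B2] and [B1, §2].

* $S$ is hermitian, and smooth on $\overline\Omega\times\overline\Omega$ off the boundary diagonal.
* $L(z,w)=-L(w,z)$. The difference $L(z,w)-\frac1{2\pi(z-w)}$ is holomorphic in $\Omega\times\Omega$ and smooth on its closure. For $w\in\Omega$, the function $L_w$ has no zero in $\overline\Omega$.
* On $\partial\Omega$,
$$\overline{S_w}=-iL_w\tau,\qquad\text{equivalently}\qquad\overline{L_w}=-iS_w\tau. \tag{3}$$
In particular $\|L_w\|^2=\|S_w\|^2=S(w,w)$.
* The Ahlfors map $f_w=S_w/L_w$ has modulus 1 on $\partial\Omega$, vanishes at $w$, and has $f_w'(w)=2\pi S(w,w)$. So $2\pi S(w,w)\le1/\operatorname{dist}(w,\partial\Omega)$.
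* $(H^2)^\perp=\{\overline{\tau k}:k\in H^2\}$.

**Lemma 5.** *There is an absolute constant $C$ such that, for every regular $\Omega$, every $\zeta\in\partial\Omega$ and every $w\in\Omega$,*
$$\left|\frac{\partial_wL(w,\zeta)}{L(w,\zeta)}\right|\le\frac{C}{\operatorname{dist}(w,\partial\Omega)}.$$

The proof uses the imaginary part of a primitive of $L^2$, a device familiar from Smirnov's work on the Ising model [S]. It ends with Zalcman's rescaling argument [Z].

*Proof.* **Step 1: a harmonic function.** Put $\psi(w)=\tau(\zeta)L(w,\zeta)^2$. Applying (3) in each variable gives $L(w,\zeta)\tau(w)\tau(\zeta)=\overline{L(w,\zeta)}$ for $w\in\partial\Omega\setminus\{\zeta\}$. Hence
$$\psi(w)\tau(w)=|L(w,\zeta)|^2\ge0\qquad(w\in\partial\Omega\setminus\{\zeta\}). \tag{4}$$
Let $K_0,\dots,K_m$ be the components of $\hat{\mathbb C}\setminus\Omega$, with $\zeta\in K_0$. For $j\ge1$, the function $L(\cdot,\zeta)$ has a zero on $\partial K_j$. Otherwise $\psi\tau$ would have odd winding number there, contradicting (4).

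By (4), the periods of $\psi\,dw$ around $K_1,\dots,K_m$ are real. So $H=\operatorname{Im}\int\psi\,dw$ is a single-valued nonconstant harmonic function on $\Omega$. It is constant on each $\partial K_j\setminus\{\zeta\}$, and its inward normal derivative is $|L(\cdot,\zeta)|^2$.

Extend $H$ continuously to $\hat{\mathbb C}\setminus\{\zeta\}$ by a constant on each $K_j$, normalised to be 0 on $K_0$. Because of the sign of the normal derivative, the extension is subharmonic.

Near $\zeta$, let $\Psi$ be a primitive of $\psi$ with $\operatorname{Im}\Psi=H$. By reflection, $\Psi$ extends to a punctured neighbourhood of $\zeta$, and it has a simple pole at $\zeta$. It is real and increasing along the boundary. So $t=-1/\Psi$ is a local coordinate in which $\Omega$ is $\{\operatorname{Im}t>0\}$, and $H=\operatorname{Im}(-1/t)$ on that side.

**Step 2: $H>0$ in $\Omega$, and for $s>0$ the sets $\{H>s\}$ and $\{H<s\}$ are connected.** By the local formula, each of these two sets meets a small coordinate disc about $\zeta$ in a connected set. By the maximum principle, every component of $\{H>s\}$ has $\zeta$ in its closure. So there is only one.

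One component of $\{H<s\}$ contains $K_0\setminus\{\zeta\}$ and all points of $\{H<s\}$ near $\zeta$. On any other component, $H$ would attain a minimum. It cannot do so in $\Omega$, so it would do so on some $K_j$ with $j\ge1$. Hopf's lemma would then make the normal derivative positive on all of $\partial K_j$, contradicting the zero found in Step 1.

The same argument shows that $\{H<0\}$ is empty. So $H>0$ in $\Omega$.

**Step 3: a forbidden pattern.** There are no polygonal arcs $\alpha,\beta\subset\Omega$ that meet exactly once, transversally, and satisfy
$$H>\max_\beta H\ \text{ at both ends of }\alpha,\qquad H<\min_\alpha H\ \text{ at both ends of }\beta. \tag{5}$$
Indeed, for such arcs $0<\min_\alpha H\le\max_\beta H$. By Step 2, we could close up $\alpha$ inside $\{H>\max_\beta H\}$ and close up $\beta$ inside $\{H<\min_\alpha H\}$. This would give two closed curves on the sphere with intersection number $\pm1$, which is impossible.

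However, the function $\operatorname{Im}e^z$ does satisfy (5). Take the arcs with successive vertices
$$\alpha:\ 1+\tfrac{\pi i}2,\ \tfrac{\pi i}2,\ \tfrac{5\pi i}2,\ 1+\tfrac{5\pi i}2;\qquad\beta:\ 1+\tfrac{3\pi i}2,\ -1+\tfrac{3\pi i}2,\ -1+\tfrac{7\pi i}2,\ 1+\tfrac{7\pi i}2 .$$
The two inequalities read $e>1/e$ and $-e<-1$.

**Step 4: rescaling.** Suppose the lemma is false. Then there are $\Omega_n,\zeta_n,w_n$ such that $k_n=\psi_n'/\psi_n$ and $d_n=\operatorname{dist}(w_n,\partial\Omega_n)$ satisfy $d_n|k_n(w_n)|\to\infty$.

Let $z_n$ maximise $(d_n/2-|z-w_n|)\,|k_n(z)|$ on $|z-w_n|\le d_n/2$. The maximum $M_n$ tends to infinity. Put $\rho_n=1/k_n(z_n)$. The function $\rho_nk_n(z_n+\rho_nz)$ equals 1 at $z=0$, and is bounded by $(1-|z|/M_n)^{-1}$ for $|z|<M_n$. By the theorems of Montel and Liouville, it tends to 1 locally uniformly on $\mathbb C$.

Hence $\psi_n(z_n+\rho_nz)/\psi_n(z_n)\to e^z$. Along a subsequence, for some real $\vartheta$,
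$$\frac{H_n(z_n+\rho_nz)-H_n(z_n)}{|\rho_n\psi_n(z_n)|}\longrightarrow\operatorname{Im}\big(e^{z+i\vartheta}-e^{i\vartheta}\big)$$
locally uniformly. So $H_n$ exhibits the pattern (5) for large $n$, contradicting Step 3. ∎

## 4. Producing the data for Proposition 4

Throughout this section we assume the following.

**Setting.** $U\subset\mathbb C$ is a domain, and $\Omega_n$ are regular domains such that each compact subset of $U$ lies in $\Omega_n$ for large $n$. A regular domain $U_0$ has its closure in $U$ and in every $\Omega_n$. The sets $V_1,V_2,V_3$ are distinct components of $\hat{\mathbb C}\setminus\overline{U_0}$. For each $j$ there is a nonconstant function $\varphi_j$, holomorphic on a domain that contains $\hat{\mathbb C}\setminus V_j$ and every $\overline{\Omega_n}$, with $|\varphi_j|\le1$ on every $\Omega_n$.

**Proposition 6.** *There is a 4×4 matrix $T$ with spectrum in $U$ that has the following two properties.*

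*(1) $\|h(T)\|\le1$ whenever $h$ is holomorphic and bounded by 1 on $\Omega_n$ for all large $n$.*

*(2) Along a subsequence, there are holomorphic 2×2 matrix functions $F_n$ on $\Omega_n$, of norm at most 1, that converge on $U$ to a function $F$ with $\|F(T)\|>1$.*

Convergence on $U$ always means locally uniform convergence. We pass to subsequences freely, and constants do not depend on $n$.

Let $\Gamma_j=\partial V_j$, oriented as part of $\partial U_0$, and let $\Sigma_{n,j}=\partial\Omega_n\cap V_j$. Cauchy's theorem on $\Omega_n\cap V_j$ allows us to move integrals from $\Sigma_{n,j}$ to $\Gamma_j$.

### 4.1. Limit kernels

The kernels $S_n$ are locally bounded on $U\times U$. Hence every sequence $v_n\in H^2(\Omega_n)$ with bounded norms is a normal family on $U$.

By antisymmetry, $L_n(\cdot,w)^2$ has no residue at $w$. So
$$L_n(z,w)^2=\frac1{4\pi^2(z-w)^2}+\frac1{2\pi i}\int_{\partial\Omega_n}\frac{L_n(\zeta,w)^2}{\zeta-z}\,d\zeta .$$
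Thus the functions $2\pi(z-w)L_n(z,w)$ are locally bounded. They have no zeros and equal 1 on the diagonal. We may assume that $S_n\to S$ and $L_n\to L$. By Hurwitz's theorem, $(z-w)L(z,w)$ has no zeros.

Put $\gamma(w)=2\pi S(w,w)$ and $f_w=S_w/L_w$. Then $f_w$ is the limit of the Ahlfors maps $f_{n,w}$, and $f_w'(w)=\gamma(w)$.

Let $\mathcal F$ be the set of all subsequential limits on $U$ of sequences $h_n$ in the unit ball of $H^\infty(\Omega_n)$. It is compact, is invariant under automorphisms of $\mathbb D$, and contains every $f_w$.

Let $h\in\mathcal F$ with $h(w)=0$. We can choose its approximants with $h_n(w)=0$. Then $h_nL_n(\cdot,w)$ lies in $H^2$ and takes the value $h_n'(w)/2\pi$ at $w$. Therefore
$$\|h_nL_n(\cdot,w)-S_n(\cdot,w)\|^2\le2S_n(w,w)-\tfrac1\pi\operatorname{Re}h_n'(w).$$
Rotating $h$ and passing to the limit gives
$$|h'(w)|\le\gamma(w),\quad\text{with equality only if $h$ is a unimodular multiple of }f_w. \tag{6}$$
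It follows that $|h'|\le\gamma\,(1-|h|^2)$ for all $h\in\mathcal F$. Since $\varphi_1\in\mathcal F$ is nonconstant, we can fix $a_0\in U$ with $\gamma(a_0)>0$.

Integrating Lemma 5 along paths gives, for each compact $K\subset U$ and all large $n$,
$$|L_n(\zeta,w)|\le C_K|L_n(\zeta,w')|\qquad(w,w'\in K,\ \zeta\in\partial\Omega_n). \tag{7}$$

### 4.2. Two real differentials

On a single regular domain we could use the differentials of harmonic measures. To get bounds independent of $n$, we construct substitutes.

**Lemma 7.** *Let $v_n\in H^2(\Omega_n)$ converge on $U$ to $v$. If $\liminf\int_{\Sigma_{n,j}}|v_n|^2ds=0$ for some $j$, then $v\equiv0$.*

*Proof.* For $z\in U_0$ and $k\ge0$ we have, along a subsequence,
$$\int_{\Gamma_j}\frac{v^2\varphi_j^k}{w-z}\,dw=\lim\int_{\Sigma_{n,j}}\frac{v_n^2\varphi_j^k}{w-z}\,dw=0 .$$
So this Cauchy integral vanishes off $\overline{V_j}$. By the jump formula, each $v^2\varphi_j^k$ extends holomorphically from $\Gamma_j$ to $V_j$.

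If $v\not\equiv0$, the cases $k=0,1$ show that $\varphi_j$ extends meromorphically to $V_j$. Since $k$ is arbitrary, the extension has no poles. Then $\varphi_j$ is holomorphic on the sphere, hence constant, a contradiction. ∎

**Lemma 8.** *For $j=1,2$ there are $\omega_{n,j}\in H^\infty(\Omega_n)$ such that, almost everywhere on $\partial\Omega_n$,*
$$\omega_{n,j}\tau\ \text{ is real},\qquad|\omega_{n,j}|\le C|L_n(\cdot,a_0)|^2 . \tag{8}$$
*Along a subsequence they converge on $U$ to linearly independent functions $\omega_1,\omega_2$.*

*Proof.* Fix $j\in\{1,2\}$. Let $\chi$ be the indicator function of $\Sigma_{n,j}$, and let $P$ be the Szegő projection. For $h\in H^2(\Omega_n)$ put
$$Q_nh=P(\chi h),\qquad G_nh=\chi h-Q_nh .$$
Then $0\le Q_n\le I$ and $G_n^*G_n=Q_n-Q_n^2$.

Write $G_nh=\overline{\tau k}$ with $k\in H^2$. The reproducing property and Cauchy's theorem give
$$\overline{k(z)}=\int_{\partial\Omega_n}S_n(w,z)\,(G_nh)(w)\,dw=\int_{\Gamma_j}S_n(w,z)h(w)\,dw .$$
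So $G_n$ is compact. Moreover, by (3) and (7),
$$|k|\le C\|h\|\,|L_n(\cdot,a_0)|\quad\text{on }\partial\Omega_n. \tag{9}$$

We claim that $\liminf\|G_n\|>0$. Otherwise put $s_n=S_n(\cdot,a_0)$ and $v_n=Q_ns_n$. Along a subsequence, $\|\chi s_n-v_n\|\to0$ and $v_n\to v$ on $U$. Lemma 7 on $\Sigma_{n,3}$ gives $v\equiv0$. Lemma 7 on $\Sigma_{n,j}$ gives $S_{a_0}-v\equiv0$. This contradicts $\gamma(a_0)>0$.

The top eigenspace of $Q_n-Q_n^2$ is finite-dimensional and invariant under $Q_n$. So for large $n$ there is a unit vector $h_n$ with
$$Q_nh_n=\lambda_nh_n,\qquad\lambda_n(1-\lambda_n)=\|G_n\|^2\ge c>0 .$$
Write $G_nh_n=(\chi-\lambda_n)h_n=\overline{\tau k_n}$, and put $\omega_{n,j}=h_nk_n\in H^1$. On the boundary,
$$\omega_{n,j}\tau=(\chi-\lambda_n)|h_n|^2,\qquad|\omega_{n,j}|\le|k_n|^2/c .$$
With (9), this gives (8) and shows that $\omega_{n,j}\in H^\infty$.

Pass to a subsequence on which $h_n$ and $k_n$ converge on $U$, and let $\omega_j=\lim\omega_{n,j}$. Since $\int\chi|h_n|^2ds=\lambda_n$,
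$$\int_{\Gamma_j}\omega_{n,j}\,dz=\lambda_n(1-\lambda_n)\ge c,\qquad\int_{\Gamma_i}\omega_{n,j}\,dz=-\lambda_n\int_{\Sigma_{n,i}}|h_n|^2ds\quad(i\ne j).$$
The first formula shows that $\lim h_n\not\equiv0$. By Lemma 7, the second quantity then has a strictly negative limit. So the periods of $\omega_1$ and $\omega_2$ on $(\Gamma_1,\Gamma_2,\Gamma_3)$ have the signs $(+,-,-)$ and $(-,+,-)$. Hence the two functions are linearly independent. ∎

### 4.3. Choice of the two points

Define
$$\Delta(a,b)=\gamma(b)^2(1-|f_a(b)|^2)^2-|f_a'(b)|^2 .$$
This function is nonnegative and real-analytic on $U\times U$.

**Lemma 9.** $\Delta\not\equiv0$.

*Proof.* Put $a=a_0$ and $f=f_a$, and suppose $\Delta(a,\cdot)\equiv0$. Polarisation gives
$$4\pi^2S(z,w)^2\big(1-f(z)\overline{f(w)}\big)^2=f'(z)\overline{f'(w)}.$$
Taking $w=a$ and then $w=z$, we obtain
$$\frac{|S(z,a)|^2}{S(a,a)}=\frac{|f'(z)|}{2\pi}=(1-|f(z)|^2)S(z,z). \tag{10}$$

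Let $u_n=\omega_{n,1}/L_n(\cdot,a)$. By (8), these functions have bounded norms in $H^2(\Omega_n)$. Since $u_n(a)=0$, we have $u_n\perp S_n(\cdot,a)$. By (3) and (8), $f_{n,a}\bar u_n=iu_n\tau$ on the boundary. So $u_n\perp f_{n,a}H^2$ by Cauchy's theorem.

The subspaces $f_{n,a}H^2$ and $\mathbb C\,S_n(\cdot,a)$ are orthogonal to each other. Subtracting their reproducing kernels from $S_n$ gives
$$|u_n(z)|^2\le\|u_n\|^2\left((1-|f_{n,a}(z)|^2)S_n(z,z)-\frac{|S_n(z,a)|^2}{S_n(a,a)}\right).$$
By (10), the right side tends to 0. Thus $\omega_1\equiv0$, a contradiction. ∎

*Proof of Proposition 6.* The four functions
$$\Delta(a,b),\qquad\Delta(b,a),\qquad S(b,a),\qquad\omega_1(a)\omega_2(b)-\omega_1(b)\omega_2(a)$$
are real-analytic on $U\times U$, and none vanishes identically. Choose $(a,b)$ where all four are nonzero. Then $a\ne b$ and $\gamma(a),\gamma(b)>0$. Put
$$f=f_a,\qquad g=f_b,\qquad p_j=\frac{\omega_j}{L_aL_b}.$$
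Hypothesis (i) of Proposition 4 is (6). Hypothesis (ii) holds by the choice of $(a,b)$. So does (iii), because $p_j$ vanishes at $a$ and $b$, with
$$p_j'(a)=\frac{2\pi\omega_j(a)}{L(a,b)},\qquad p_j'(b)=\frac{2\pi\omega_j(b)}{L(b,a)} .$$

The function $p_j$ is the limit of $p_{n,j}=\omega_{n,j}/\big(L_n(\cdot,a)L_n(\cdot,b)\big)\in H^\infty(\Omega_n)$. By (7) and (8), $|p_{n,j}|\le M$ for some $M$ independent of $n$. By (3), on $\partial\Omega_n$,
$$\overline{p_{n,j}}=\frac{\omega_{n,j}\tau^2}{(-i\tau)^2S_n(\cdot,a)S_n(\cdot,b)}=-\frac{p_{n,j}}{f_{n,a}f_{n,b}} .$$
So for real $\eta$ the matrix function
$$F_n=(1+M^2\eta^2)^{-1/2}\begin{pmatrix}f_{n,a}&\eta p_{n,j}\\ \eta p_{n,j}&f_{n,b}\end{pmatrix}$$
has orthogonal columns of length at most 1 on the boundary. Hence $\|F_n\|\le1$ on $\Omega_n$. Proposition 4, applied with this $M$, supplies $j$, $\eta$ and $T$ with the required properties. ∎

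## 5. Proofs of Theorems 1 and 2

We use one topological remark. Suppose three points lie in distinct components of $\hat{\mathbb C}\setminus U$. Then they lie in distinct components $V_1,V_2,V_3$ of $\hat{\mathbb C}\setminus\overline{U_0}$, for some regular $U_0$ with $\overline{U_0}\subset U$. To see this, exhaust $U$ by regular domains and recall that a decreasing intersection of continua is connected.

*Proof of Theorem 1.* Choose $\lambda_1,\lambda_2,\lambda_3\in\mathbb C\setminus X$ in distinct components of $\hat{\mathbb C}\setminus U$, and take $U_0$ and $V_j\ni\lambda_j$ as above.

Let $N_n\supset X$ be an open set, within distance $1/n$ of $X$, that is a finite union of regular domains with disjoint closures. Let $\Omega_n$ be its component containing $U$. After discarding finitely many $n$, the Setting holds with $\varphi_j=c/(z-\lambda_j)$ for a small $c>0$.

Let $T$ be given by Proposition 6. A rational function with $|r|<1$ on $X$ is bounded by 1 on $\Omega_n$ for large $n$. So $X$ is a spectral set for $T$.

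For some $n$ we have $\|F_n(T)\|>1$. Extend $F_n$ by zero to the other components of $N_n$. By Runge's theorem, it can be approximated uniformly near $X$ by rational matrix functions. A close enough approximation is the required $F$. ∎

*Proof of Theorem 2.* The implication (a)⇒(b) is trivial.

(c)⇒(a). Fill in any complementary component of $\Omega^*$ that is a point. If $\Omega^*$ is now the sphere, then $H^\infty(\Omega)=\mathbb C$ and (a) is trivial. Otherwise there is a conformal map $\phi$ of $\Omega^*$ onto a disc or a nondegenerate annulus $W$.

The set $\overline W$ is spectral for $\phi(T)$. By the theorems of Sz.-Nagy and Agler, the matrix inequality holds for rational functions of $\phi(T)$.

A bounded matrix function $F$ on $\Omega$ extends to $\Omega^*$ with the same norm, by (c) applied to the functions $\langle Fu,v\rangle$. The Fejér means of the Laurent series of $F\circ\phi^{-1}$ are rational, are bounded by $\|F\|_\infty$, and converge locally uniformly on $W$. Hence $\|F(T)\|\le\|F\|_\infty$.

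(b)⇒(c). Let $E=\hat{\mathbb C}\setminus\Omega$. Let $E^*$ be the closed set of points $z\in E$ such that, for every closed disc $D$ centred at $z$, the set $E\cap D$ is non-removable for bounded holomorphic functions.

Removability is a local property, and removable sets are totally disconnected [G]. So $\Omega$ is dense in the domain $\Omega^*=\hat{\mathbb C}\setminus E^*$, and bounded holomorphic functions extend to $\Omega^*$ with the same norm. Also, every nondegenerate component of $E$ lies in $E^*$. So each component of $E^*$ is a component of $E$.

If (c) fails, then $E^*$ contains three points in distinct components of $E$. Take $U=\Omega$, take $U_0$ and $V_j$ as above, and let $\Omega_n\supset\overline{U_0}$ be a regular exhaustion of $\Omega$. Each compact set $E\cap V_j$ is non-removable, so its complement carries a nonconstant holomorphic $\varphi_j$ with $|\varphi_j|\le1$. The Setting holds, and the pair $T,F$ of Proposition 6 violates (b). ∎

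## 6. Bordered Riemann surfaces

We now prove Theorem 3. The cone separation, the reproducing kernel for harmonic measure, and the use of noncommuting projections as boundary masses follow [DM] and [AHR]. The new step is to reduce the problem to Lemma 10, a statement about meromorphic functions on the double.

Let $\hat R$ be the double of $R$, with involution $\sigma$, and put $R'=\sigma R$. Its genus $g$ is at least 2, since $R$ is neither a disc nor an annulus.

### 6.1. A matrix inner function

Choose a basis of the holomorphic differentials on $\hat R$ that are real along $\partial R$. Evaluating them on a positive tangent field gives a map $c:\partial R\to\mathbb R^g$.

A nonzero real combination of these differentials has finitely many zeros, and its integral over $\partial R$ is 0. So no arc is mapped into a linear hyperplane, and 0 is interior to the convex hull of $c(\partial R)$.

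Choose finitely many points whose images have 0 in the interior of their convex hull. Perturb them so that any $g$ of the images are linearly independent. By Carathéodory's theorem, after rescaling the tangent field, we obtain points $x_0,\dots,x_g$ among them with $\sum_{k=0}^gc(x_k)=0$.

Add new points $x_{g+1}$ near $x_1$ and $x_{g+2}$ near $x_2$. The quotient of $\mathbb R^g$ by the span of $c(x_0),c(x_3),\dots,c(x_g)$ is a line. In a suitable coordinate on it, the vectors $c(x_1),c(x_2),c(x_{g+1}),c(x_{g+2})$ have images $1,-1,\mu,-\nu$, with $\mu,\nu$ near 1.

Let $P,Q$ be noncommuting rank-one orthogonal projections of $\mathbb R^2$, and put
$$A_1=P,\qquad A_{g+1}=(I-P)/\mu,\qquad A_2=Q,\qquad A_{g+2}=(I-Q)/\nu .$$
Then there are unique real symmetric matrices $A_0,A_3,\dots,A_g$ with
$$\sum_{k=0}^{g+2}c(x_k)\otimes A_k=0 .$$
They tend to $I$ as $x_{g+1}\to x_1$ and $x_{g+2}\to x_2$. Fix the two new points so that these matrices are positive definite.

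Take local coordinates $t_k$ centred at $x_k$ in which $R$ is $\{\operatorname{Im}t_k>0\}$ and $\partial/\partial t_k$ is the chosen tangent vector. By the Mittag-Leffler theorem for compact surfaces [FK], a meromorphic function with principal parts $r_k/t_k$ and no other poles exists exactly when $\sum r_kc(x_k)=0$. These vectors $(r_k)$ form a space of dimension 3.

So there is a symmetric matrix function $\Phi$ on $\hat R$ with principal parts $-A_k/t_k$. After averaging with $\overline{\Phi\circ\sigma}$, it is real on $\partial R$. The maximum principle gives $\operatorname{Im}\Phi>0$ in $R$. Hence
$$\Theta=(\Phi-i)(\Phi+i)^{-1}$$
is meromorphic on $\hat R$, holomorphic on $\overline R$, strictly contractive in $R$ and unitary on $\partial R$.

Let $\mathcal E$ be the space of $\mathbb C^2$-valued meromorphic functions on $\hat R$ whose only poles are simple poles at the $x_k$, with residue in the range of $A_k$.

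**Lemma 10.** *If $0\ne v\in\mathcal E$, $h$ is meromorphic on $\hat R$ and $hv\in\mathcal E$, then $h$ is constant.*

*Proof.* The $A_k$ span the symmetric 2×2 matrices. So the residues of the three entries of $\Phi$ span the 3-dimensional space above. Thus $v=v_0+\Lambda(\Phi)$, where $v_0$ is constant and $\Lambda$ is a linear map from symmetric matrices to $\mathbb C^2$.

By the residue condition, the binary cubic $\det(\xi,\Lambda(\xi\xi^t))$ vanishes on the four distinct ranges of $P,I-P,Q,I-Q$. So it vanishes identically. This forces $\Lambda(\xi\xi^t)=\xi\xi^td$ for some $d\in\mathbb C^2$. Hence $v=v_0+\Phi d$, and likewise $hv=v_0'+\Phi d'$.

The coefficient of $t_0^{-2}$ in the identity $\det(v,hv)\equiv0$ is $\det A_0\cdot\det(d,d')$. So $d$ and $d'$ are linearly dependent. Therefore $(\alpha+\beta h)v$ is a constant vector $e$ for some $(\alpha,\beta)\ne(0,0)$.

If $h$ is nonconstant, then $e\ne0$, and both $v$ and $hv$ are parallel to $e$. So $A_kd$ and $A_kd'$ lie in $\mathbb Ce$ for all $k$. This forces $d=d'=0$. Then $v$ and $hv$ are constant, and so is $h$, a contradiction. ∎

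### 6.2. The Hardy space

Fix $z_0\in R$. Harmonic measure at $z_0$ is the restriction to $\partial R$ of a meromorphic differential $m$ on $\hat R$, with no zeros or poles on $\partial R$. Let $D$ be the part of its divisor in $R'$, so that $\deg D=g-1$. Let $K$ be a canonical divisor. Let $k_w=k(\cdot,w)$ be the reproducing kernel of $H^2=H^2(m)$. Note that $k_{z_0}=1$.

We use the classical description of the annihilator [R]: a function $u\in L^2(m)$ is orthogonal to $H^2$ if and only if $\bar um$ is the boundary value of a holomorphic differential of class $H^2$ on $R$. By reflection, this means that $u$ extends to $R'$, of class $H^2$ near the boundary, with divisor at least $-D$. Functions with matching $H^2$ boundary values from the two sides continue analytically across $\partial R$. We need three consequences.

**(A)** We have $h^0(D)=0$, since $H^2\cap(H^2)^\perp=0$. By Riemann–Roch, $h^0(K-D)=0$, and $h^0(K-D+q)=1$ for every point $q$.

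**(B)** The differential $\overline{k_w}\,m$ extends to $R$ with a simple pole at $w$ and no other. To see this, subtract a differential on $\overline R$ whose only pole is simple, at $w$, with residue $1/(2\pi i)$. So $k_w$ is meromorphic on $\hat R$, with divisor at least $-D-\sigma w$.

For fixed $q\in R'$, we have $\operatorname{ord}_qk_w=-D(q)$ for all but finitely many $w$. Indeed, if this fails and $\sigma w\ne q$, then $h^0(D+\sigma w-q)>0$. By Riemann–Roch, $h^0(K-D+q-\sigma w)>0$. By (A), this puts $\sigma w$ in the unique effective divisor of class $K-D+q$.

**(C)** The space $\mathcal K=(H^2)^2\ominus\Theta(H^2)^2$ has reproducing kernel $(I-\Theta(z)\Theta(w)^*)k(z,w)$. Each $u\in\mathcal K$ is meromorphic on $\hat R$ and holomorphic on $\overline R$, and $\Theta^{-1}u$ has divisor at least $-D$ on $R'$. In particular $\dim\mathcal K<\infty$.

### 6.3. Proof of Theorem 3

For a finite set $Z\subset R$ containing $z_0$, let $\mathcal C_Z$ be the convex cone generated by the kernels
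$$a(z)\big(1-h(z)\overline{h(w)}\big)a(w)^*\qquad(z,w\in Z),$$
where $a:Z\to\mathbb C^2$ is arbitrary and $h:R\to\mathbb D$ is holomorphic with $h(z_0)=0$. This cone is closed, because the generators with $\sum|a(z)|^2=1$ form a compact set on which the trace is positive.

**Claim.** *For some $Z$, the kernel $I-\Theta(z)\Theta(w)^*$ is not in $\mathcal C_Z$.*

Suppose otherwise, and take increasing sets $Z_n$ with dense union. In a decomposition on $Z_n$, choose a term $(a_n,h_n)$ with $a_n(z_0)\ne0$.

Every kernel $(1-h(z)\overline{h(w)})k(z,w)$ is positive semidefinite. So the chosen term, multiplied by $k$, is dominated on $Z_n$ by the kernel of $\mathcal K$. Domination of positive matrices implies inclusion of their ranges. Hence
$$a_n\big(1-\overline{h_n(w)}h_n\big)k_w\in\mathcal K|_{Z_n}\qquad\text{whenever }w\in Z_n\text{ and }a_n(w)\ne0 .$$
Taking $w=z_0$ shows that, after scaling, $a_n$ is the restriction of a unit vector of $\mathcal K$.

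Pass to a subsequence with $a_n\to a\ne0$ in $\mathcal K$ and $h_n\to h$ on $R$. Restriction to a fixed large $Z_N$ is injective on the finite-dimensional space $\mathcal K$. So in the limit
$$a\big(1-\overline{h(w)}h\big)k_w\in\mathcal K\qquad\text{for a dense set of }w\in R. \tag{11}$$
The functions $k_w$ are linearly independent and $\dim\mathcal K<\infty$, so $h\not\equiv0$. Thus $h$ is nonconstant. By (11), (B) and (C), it is meromorphic on $\hat R$. Being bounded on $R$, it is holomorphic on $\overline R$.

Fix $q\in R'$. By (B), we can choose $w$ in (11) with $\operatorname{ord}_qk_w=-D(q)$, $h(w)\ne0$ and $\overline{h(w)}h(q)\ne1$. Then (C) gives
$$\operatorname{ord}_q(\Theta^{-1}a)+\min(0,\operatorname{ord}_qh)\ge0 .$$
So $\Theta^{-1}a$ and $h\Theta^{-1}a$ are holomorphic on $R'$. Put
$$v=(\Phi+i)a=(\Phi-i)\Theta^{-1}a .$$
Using the first expression on $\overline R$ and the second on $R'$, we see that $v$ and $hv$ lie in $\mathcal E$. This contradicts Lemma 10 and proves the claim.

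Take $Z$ as in the claim. There is a real linear functional $\ell$ on hermitian kernels that is nonnegative on $\mathcal C_Z$ and negative at $I-\Theta\Theta^*$. Then $\|a\|^2=\ell(aa^*)$ is a Hilbert seminorm on the functions $a:Z\to\mathbb C^2$. Multiplication by $h$ is contractive whenever $\|h\|_\infty\le1$ and $h(z_0)=0$.

So multiplication defines a finite-dimensional unital representation $\pi$ of $A(R)$ on the quotient by the null vectors. Composing with automorphisms of $\mathbb D$ shows that $\pi$ is contractive.

For the constant basis vectors $e_1,e_2$ we have $\Theta e_j=\sum_i\pi(\Theta_{ij})e_i$, and
$$\sum_j\|e_j\|^2-\sum_j\|\Theta e_j\|^2=\ell(I-\Theta\Theta^*)<0 .$$
So applying $\pi$ entrywise to the contractive function $\Theta^t$ gives an operator of norm greater than 1. ∎
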